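\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]

\newtheorem{lm}[theorem]{Lemma}
\newtheorem{tr}[theorem]{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\Gz}{G_{\zeta}}
\newcommand{\Bz}{B_{\zeta}}
\newcommand{\ub}{u^{\geq 0}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Cohomology of Frobenius--Lusztig kernels]{Finite generation of cohomology for quantum groups and Frobenius--Lusztig kernels in positive characteristic}
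\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider Lusztig's quantum group at a root of unity of odd order (prime to $3$ in type $G_2$) over a field of good positive characteristic. We prove that all its Frobenius--Lusztig kernels, and more generally all its finite quantum subgroups, have finitely generated cohomology. This follows from a quantum version of the theorem of Touz\'e and van der Kallen. The universal classes needed for the proof are constructed with the help of the Steinberg module. If the order of the root of unity exceeds the Coxeter number, we also express the cohomology of a Frobenius--Lusztig kernel through that of the classical Frobenius kernel.
\end{abstract}
\maketitle

\section*{Introduction}

A finite-dimensional Hopf algebra $H$ over a field $k$ has {\it finitely generated cohomology} if $H^{\bullet}(H,k)$ is a finitely generated algebra and $H^{\bullet}(H,M)$ is a finitely generated module over it for every finite-dimensional $H$-module $M$. The theory of support varieties rests on this property. Friedlander and Suslin \cite{fs} established it for finite group schemes, and Etingof and Ostrik \cite{eo} conjectured that it always holds; see \cite{bergh} for a recent discussion. Among the known cases are finite supergroup schemes \cite{drup2}, Drinfeld doubles of finite group schemes \cite{fn, neg}, and small quantum groups in characteristic zero \cite{gk, bnpp, mpsw}.

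Let $G$ be a simple simply connected algebraic group in characteristic $p>0$, and let $\Gz$ be the corresponding quantum group at a root of unity $\zeta\in k$ of order $\ell$. In this situation the small quantum group $u$ is only the first member of a chain
$$u=U_{\zeta}(G_0)\subset U_{\zeta}(G_1)\subset U_{\zeta}(G_2)\subset\ldots$$
of finite-dimensional Hopf algebras, the {\it Frobenius--Lusztig kernels}. They are the quantum counterparts of the Frobenius kernels $G_r$. Their cohomology was investigated by Drupieski \cite{drup1}, who obtained finite generation for the nilpotent and Borel subalgebras of $U_{\zeta}(G_r)$, and for $U_{\zeta}(G_1)$ in types $A$ and $D$. To our knowledge, the problem for $U_{\zeta}(G_r)$ in general has remained open.

The obstacle is visible in the spectral sequence
$$H^i(G_r, H^j(u,k))\Rightarrow H^{i+j}(U_{\zeta}(G_r),k).$$
It has infinitely many rows and columns, so finite generation of its second page does not suffice. One needs many permanent cycles. In the classical theory they come from the universal classes of \cite{fs} and \cite{tou}, which are constructed for $GL_n$ by means of strict polynomial functors and then restricted to subgroups. There is no comparable reduction of an arbitrary quantum group to type $A$.

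We take our approach from \S 10 of Zubkov's paper \cite{zub}. There it is shown that a Steinberg supermodule over $GL(m|n)$ is injective over the Frobenius kernel and has only scalar endomorphisms over it. By tensoring it with Frobenius twists, questions about the supergroup are turned into questions about its even Frobenius quotient. For algebraic groups this method goes back to \cite{and, don, hab}. We apply it to cochain complexes. The quantum Steinberg module yields an exact functor that undoes the Frobenius twist. It converts classes of the small quantum group that are equivariant for the {\it adjoint} action, in the derived sense, into cohomology classes of the big quantum group (Theorem \ref{universal}). Classes of the first kind can be written down by means of a Koszul complex.

Assume that $p$ is good for $G$ and that $\ell$ is odd, and prime to $3$ in type $G_2$. We prove that $H^{\bullet}(\Gz, A)$ is a finitely generated algebra whenever $A$ is the Frobenius twist of a finitely generated commutative $G$-algebra, together with the corresponding statement for modules (Theorem \ref{cfg}). This is the quantum version of the theorem of Touz\'e and van der Kallen \cite{tvdk}, which is used in the proof. It follows that every finite-dimensional Hopf subalgebra of Lusztig's algebra has finitely generated cohomology (Theorem \ref{finite}). In particular, this holds for $U_{\zeta}(G_r)$ in all types and for all $r$. Neither $p$ nor $\ell$ has to be larger than the Coxeter number $h$. For $\ell>h$ we obtain in addition
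$$H^n(U_{\zeta}(G_r),k)\simeq\bigoplus_{d\geq 0}H^{n-2d}(G_r, k[\cN]_d),$$
where $\cN$ is the nilpotent cone (Corollary \ref{formula}). Bad primes and the remaining roots of unity are not covered by our proof.

Several other ingredients have earlier sources. Ginzburg and Kumar \cite{gk} studied the cohomology of $u$ through the De Concini--Kac algebra, and an equivariant refinement in characteristic zero is due to Arkhipov, Bezrukavnikov and Ginzburg \cite{abg}. Equivariant deformations were used to prove finite generation in \cite{fn, neg}, and the finiteness argument in Proposition \ref{operators} is a form of Gulliksen's \cite{gul}. The connection between Steinberg modules and Frobenius contraction is the subject of \cite{groskan}. Frobenius splitting has been used to descend formality statements in \cite{vdk} and \cite{pet}.

The first two sections fix notation and recall standard facts. In the third, fourth and fifth sections we construct the equivariant classes. The sixth section deals with the Steinberg module and the universal classes. The main theorems are proved in the seventh and eighth sections, and the last section contains examples.

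\section{Quantum groups and their representations}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\Phi$ be an irreducible root system with simple roots $\alpha_i$, Cartan matrix $(a_{ij})$, weight lattice $X$ and Coxeter number $h$, and let $\rho$ be half the sum of the positive roots. The invariant form is normalized by $(\alpha,\alpha)=2$ for short roots. Let $G$ be the simply connected group of type $\Phi$ over $k$, with maximal torus $T$. Denote by $B=TN$ the Borel subgroup corresponding to the {\it positive} roots, and by $N^-$ the unipotent subgroup opposite to $N$. The following assumptions are in force throughout.
\begin{itemize}
\item The prime $p$ is good for $\Phi$. This means that $p$ is arbitrary in type $A$, $p>2$ in types $B, C, D$, $p>3$ in types $E_6, E_7, F_4, G_2$, and $p>5$ in type $E_8$.
\item The element $\zeta\in k$ is a root of unity of odd order $\ell>1$, and $3\nmid\ell$ in type $G_2$. Necessarily $p\nmid\ell$.
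\end{itemize}

Our conventions are those of \cite{janq}. The quantized enveloping algebra $\bU$ over $\mathbb{Q}(v)$ has generators $E_i, F_i, K_i^{\pm 1}$, and
$$\Delta(E_i)=E_i\otimes 1+K_i\otimes E_i,\quad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\quad S(E_i)=-K_i^{-1}E_i .$$
We put $v_i=v^{(\alpha_i,\alpha_i)/2}$, and write $\Delta(x)=\sum x_1\otimes x_2$ and $\ad(x)y=\sum x_1yS(x_2)$.

Let $\cA$ be the localization of $\mathbb{Z}[v]$ at the kernel of the map $\mathbb{Z}[v]\to k$, $v\mapsto\zeta$. The image of $v_i^2$ in $k$ has order $\ell$. Hence $v_i-v_i^{-1}$ is a unit of $\cA$, and the quantum integer $[m]_i$ is a unit exactly when $\ell\nmid m$. Let $U_{\cA}$ be Lusztig's divided power form of $\bU$, and set
$$U=(U_{\cA}\otimes_{\cA}k)/(K_i^{\ell}-1).$$
This Hopf algebra has a triangular decomposition $U^-\otimes U^0\otimes U^+$. The {\it small quantum group} $u\subset U$ is generated by all $E_i, F_i, K_i$. Let $u^+$ be generated by the $E_i$, and $\ub$ by the $E_i$ and $K_i$. Then $\ub$ is a finite-dimensional Hopf algebra, hence self-injective. It is the smash product of $u^+$ with a group of order prime to $p$. Therefore a $\ub$-module is projective, or equivalently injective, if and only if it is so over $u^+$.

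Fix a reduced expression $s_{i_1}\cdots s_{i_s}$ of the longest element of the Weyl group. It defines an ordering $\beta_1,\ldots,\beta_s$ of the positive roots and root vectors $E_{\beta_j}=T_{i_1}\cdots T_{i_{j-1}}(E_{i_j})$, where the $T_i$ are the braid operators. For $\mm\in\mathbb{Z}_{\geq 0}^s$ put
$$E^{\mm}=E_{\beta_s}^{m_s}\cdots E_{\beta_1}^{m_1},\qquad E^{(\mm)}=E_{\beta_s}^{(m_s)}\cdots E_{\beta_1}^{(m_1)},$$
and define $F_{\beta_j}$ and $F^{(\mm)}$ likewise. The elements $E^{(\mm)}$ and $F^{(\mm)}$ form bases of $U^+_{\cA}$ and $U^-_{\cA}$, respectively (see \cite{lus1} and 41.1 of \cite{lus2}). The next lemma is well known (cf. \cite{dck}).

\begin{lm}\label{rootvectors}
Each $E_{\beta_j}$ lies in the $\cA$-subalgebra of $\bU$ generated by the $E_i$. The same holds with $F$ in place of $E$.
\end{lm}
\begin{proof}
Let $D^+, D^-, D^0$ be the $\cA$-subalgebras generated by the $E_i$, the $F_i$ and the $K_i^{\pm 1}$, respectively. Since $v_i-v_i^{-1}$ is a unit, $D=D^-D^0D^+$ is a subalgebra. The only denominators in the formulas for $T_i$ are the $[m]_i$ with $1\leq m\leq -a_{ij}<\ell$, so $T_i(D)\subseteq D$. Thus $E_{\beta_j}\in D\cap\bU^+=D^+$.
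\end{proof}

A {\it $\Gz$-module} is a locally finite $U$-module that is the direct sum of its weight spaces $M_{\lambda}$, $\lambda\in X$. Let $\cG$ be the category of {\it all} $X$-graded $U^+$-modules. We let $K_i$ act in weight $\lambda$ by $\zeta^{(\lambda,\alpha_i)}$, so that $\Delta$ makes $\cG$ a monoidal category. A {\it $\Bz$-module} is a locally finite object of $\cG$. The cohomology $H^{\bullet}(\Gz,-)$ and $H^{\bullet}(\Bz,-)$ is $\Ext^{\bullet}(k,-)$ in the respective category of locally finite modules.

The quantum Kempf vanishing theorem and the tensor identity (see \cite{apw, aw, rh}) imply that restriction is an isomorphism
\begin{equation}\label{kempf}
H^{\bullet}(\Gz,M)\simeq H^{\bullet}(\Bz,M)
\end{equation}
for every $\Gz$-module $M$.

\section{Frobenius twists}

Lusztig's Frobenius map is a surjective homomorphism of Hopf algebras $\Fr : U\to\Dist(G)$ that respects the triangular decompositions. It sends $K_i$ to $1$. It sends $E_i^{(m)}$ to the divided power $e_i^{(m/\ell)}$ of the Chevalley generator if $\ell\mid m$, and to zero otherwise, and it acts on $F_i^{(m)}$ by the same rule. The Hopf subalgebra $u$ is normal in $U$, and its augmentation ideal generates $\ker\Fr$ (see \S 8 of \cite{lus1}, and \cite{aw, drup1}).

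\begin{lm}\label{frobenius}
If $\mm\notin\ell\mathbb{Z}^s$, then $\Fr(E^{(\mm)})=0$. The elements $\Fr(E^{(\ell\mm)})$ form a basis of $\Dist(N)$, and the kernel of $\Fr|_{U^+}$ is the ideal generated by the $E_i$. The analogous statements hold for $U^-$.
\end{lm}
\begin{proof}
If $\ell\nmid m$, then $E_{\beta_j}^{(m)}$ is a scalar multiple of $E_{\beta_j}E_{\beta_j}^{(m-1)}$. By Lemma \ref{rootvectors} it belongs to the ideal generated by the $E_i$. Consequently the elements $\Fr(E^{(\ell\mm)})$ span $\Dist(N)$. In each weight their number equals the dimension of the weight space of $\Dist(N)$.
\end{proof}

Let $L$ be an $X$-graded $\Dist(N)$-module. Its {\it Frobenius twist} $L^{[1]}\in\cG$ is obtained by letting $U^+$ act through $\Fr$ and multiplying all weights by $\ell$. The functor $L\mapsto L^{[1]}$ is monoidal. Rational $B$-modules are the same as locally finite $X$-graded $\Dist(N)$-modules. By Lemma \ref{frobenius}, twisting identifies them with the $\Bz$-modules on which $\ub$ acts trivially. Here we use that all $K_i$ act trivially in weight $\lambda$ exactly when $\lambda\in\ell X$. In the same way rational $G$-modules are identified with the $\Gz$-modules on which $u$ acts trivially.

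\begin{lm}\label{flip}
For $M\in\cG$, the ordinary flip $L^{[1]}\otimes M\to M\otimes L^{[1]}$ is a morphism in $\cG$. If $L$ is a $G$-module and $M$ is a $\Gz$-module, then it is a morphism of $\Gz$-modules.
\end{lm}
\begin{proof}
We have $\Delta(E_i^{(m)})=\sum_{a+b=m}v_i^{ab}E_i^{(a)}K_i^b\otimes E_i^{(b)}$. On $L^{[1]}\otimes M$ only the terms with $\ell\mid a$ contribute, and on $M\otimes L^{[1]}$ only those with $\ell\mid b$. In both cases $v_i^{ab}$ and $K_i^b$ act as $1$. The computation for $F_i^{(m)}$ is the same.
\end{proof}

\section{The De Concini--Kac algebra}

We realize the positive part of the De Concini--Kac algebra as a dual Verma module. In this form its relation to the flag variety can be seen directly in any characteristic.

Let $\mathbf{M}$ be the Verma module over $\bU$ with highest weight $0$ and generator $m_0$. It is a coalgebra with $\Delta(xm_0)=\sum x_1m_0\otimes x_2m_0$. Its graded dual $\mathbf{Q}$ is a $\bU$-module algebra with respect to
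$$(xf)(m)=f(S(x)m),\qquad (ff')(m)=\sum f(m_2)f'(m_1).$$

Recall from 6.12 of \cite{janq} the pairing of $\bU^{\leq 0}$ with $\bU^{\geq 0}$. It satisfies
$$(y,xx')=(\Delta(y),x'\otimes x),\quad (yy',x)=(y\otimes y',\Delta(x)),\quad (F_i,E_j)=\delta_{ij}c_i,$$
where $c_i=-(v_i-v_i^{-1})^{-1}$. For $y\in\bU^-$ and $x\in\bU^+$ one has $(yK_i^{\pm 1},x)=(y,x)=(y,xK_i^{\pm 1})$. By 8.29 and 8.30 of \cite{janq},
\begin{equation}\label{orthogonal}
(F^{(\mm)},E^{\mm'})=0 \mbox{ for } \mm\neq\mm', \qquad (F^{(\mm)},E^{\mm})\in\cA^{\times}.
\end{equation}
For $x\in\bU^+$ define $f_x\in\mathbf{Q}$ by $f_x(ym_0)=(y,x)$, where $y\in\bU^{\leq 0}$.

\begin{lm}\label{dualverma}
The map $x\mapsto f_x$ is an isomorphism of $\bU^{\geq 0}$-module algebras $\bU^+\to\mathbf{Q}$, where $\bU^{\geq 0}$ acts on $\bU^+$ by $\ad$.
\end{lm}
\begin{proof}
By the properties listed above, it is an isomorphism of graded algebras. On both sides $E_i$ acts according to the rule $E_i(ff')=E_i(f)f'+K_i(f)E_i(f')$. So it is enough to compare the two actions of $E_i$ on a generator $E_j$.

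Put $t=v^{(\alpha_i,\alpha_j)}$. Then $\ad(E_i)E_j=E_iE_j-tE_jE_i$, and
$(F_aF_b,E_iE_j)=c_ic_j(\delta_{ai}\delta_{bj}+t\delta_{aj}\delta_{bi})$. Therefore
$$(F_aF_b,\ad(E_i)E_j)=c_ic_j(1-t^2)\delta_{ai}\delta_{bj}.$$
On the other hand, $E_iF_bm_0=0$ for all $b$, whence
$$(E_if_{E_j})(F_aF_bm_0)=-\delta_{ai}\,f_{E_j}\Big(K_i^{-1}\frac{K_i-K_i^{-1}}{v_i-v_i^{-1}}F_bm_0\Big)=c_ic_j(1-t^2)\delta_{ai}\delta_{bj}.$$
\end{proof}

If $B$ acts on a variety, then $\Dist(B)$ acts by differential operators on the functions on any open subset. In particular, the coordinate ring of the open cell $N^-B/B\subset G/B$ is an $X$-graded $\Dist(N)$-module algebra. Set
$$Z=k[N^-B/B]^{[1]}.$$
The base point of $G/B$ is fixed by $B$, so evaluation at it is a morphism $Z\to k$ in $\cG$.

\begin{pr}\label{deformation}
The subalgebra $u^+$ is stable under $\ad(U^+)$, and is thereby an algebra in $\cG$. There is an augmented algebra $Q$ in $\cG$ that contains $Z$ as a central subalgebra and is free over $Z$, such that $k\otimes_ZQ\simeq u^+$ as algebras in $\cG$.
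\end{pr}
\begin{proof}
The lattice $M_{\cA}=U_{\cA}m_0$ is a $U_{\cA}$-module coalgebra with basis $F^{(\mm)}m_0$. Its graded dual $Q_{\cA}$ is a $U_{\cA}$-module algebra. By Lemma \ref{dualverma} and (\ref{orthogonal}), it is identified with the $\cA$-span of the monomials $E^{\mm}$ in $\bU^+$. Put $Q=Q_{\cA}\otimes_{\cA}k$, augmented by the projection onto weight zero. By Lemma \ref{rootvectors}, $Q$ is generated by the $E_i$.

The inclusion $Q_{\cA}\subset U^+_{\cA}$ induces an algebra map $\pi : Q\to U^+$ that intertwines the action of $U^+$ on $Q$ with the adjoint action. Its image is $u^+$, and its kernel is spanned by the $E^{\mm}$ with some $m_j\geq\ell$.

The map $\Fr$ induces a surjection of module coalgebras
$$M_{\cA}\otimes_{\cA}k\to\Dist(G)\otimes_{\Dist(B)}k.$$
The target is the coalgebra of distributions on $G/B$ at the base point, and its graded dual is $k[N^-B/B]$. By duality we get an embedding $Z\to Q$ of algebras in $\cG$. Lemma \ref{frobenius} and (\ref{orthogonal}) show that its image is spanned by the monomials $E^{\ell\mm}$.

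The element $E_i\in U^+$ acts on $Q$ by $f\mapsto E_if-K_i(f)E_i$, where the products are taken in $Q$. On $Z$ it acts as zero, and $K_i$ acts as the identity. Hence $Z$ is central. It follows that the $E^{\mm}$ with all $m_j<\ell$ form a $Z$-basis of $Q$, and that $\ker\pi$ is generated by the augmentation ideal of $Z$.
\end{proof}

\begin{lm}\label{resolution}
The trivial $Q$-module has a finite graded free resolution whose generators are indexed by the subsets $I\subseteq\Phi^+$. The generator indexed by $I$ has homological degree $|I|$ and weight $\sum_{\beta\in I}\beta$.
\end{lm}
\begin{proof}
Let $Q_j$ be the span of the monomials $E^{\mm}$ that involve only $E_{\beta_1},\ldots,E_{\beta_j}$. For $i<j$, the Levendorskii--Soibelman relation (Theorem 9.3 of \cite{dcp}) expresses $E_{\beta_i}E_{\beta_j}$ as a power of $v$ times $E_{\beta_j}E_{\beta_i}$, plus a combination of monomials in $E_{\beta_{i+1}},\ldots,E_{\beta_{j-1}}$. The coefficients lie in $\cA$, because $Q_{\cA}$ is an algebra. Thus $Q_j$ is a subalgebra of $Q$, and it is free as a right $Q_{j-1}$-module on the powers of $E_{\beta_j}$.

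The module $Y_j=Q_j\otimes_{Q_{j-1}}k$ has the basis $E_{\beta_j}^m\otimes 1$, $m\geq 0$. By the same relation, $Q_{j-1}$ acts trivially on $E_{\beta_j}\otimes 1$. This gives an exact sequence of $Q_j$-modules
$$0\to Y_j\langle\beta_j\rangle\to Y_j\to k\to 0,$$
where $\langle\beta_j\rangle$ denotes the shift of weights by $\beta_j$. A free resolution of $k$ over $Q_{j-1}$ induces a free resolution of $Y_j$ over $Q_j$. Taking mapping cones, we obtain the lemma by induction on $j$.
\end{proof}

\section{Koszul resolutions}

Let $V$ be the tangent space of $G/B$ at the base point, regarded as a $B$-module. The action of $B$ near this point need not be linearizable. The assumption on $p$ provides a substitute.

\begin{lm}\label{logarithm}
There are a connected reductive group $G'$ with the same adjoint group as $G$, and a morphism $\phi : G'\to\mathfrak{g}'=\mathrm{Lie}(G')$, such that $\phi$ commutes with conjugation, $\phi(1)=0$ and $d\phi_1=\mathrm{id}$. If $B'\subset G'$ is the Borel subgroup corresponding to $B$, then $\phi(B')\subseteq\mathfrak{b}'=\mathrm{Lie}(B')$.
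\end{lm}
\begin{proof}
The construction is that of 9.3 in \cite{br}. In type $A$ take a general linear group and $\phi(g)=g-1$. In the other types, since $p$ is good, some simple group $G'$ of type $\Phi$ has a faithful representation $W$ whose trace form is nondegenerate on $\mathfrak{g}'$ (I.5.3 of \cite{ss}). Let $\phi(g)$ be the orthogonal projection of $g-1\in\mathfrak{gl}(W)$ to $\mathfrak{g}'$.

Choose a regular dominant cocharacter $\gamma$. Then $B'$ and $\mathfrak{b}'$ consist of those points of $G'$ and $\mathfrak{g}'$ whose conjugates by $\gamma(t)$ have a limit as $t\to 0$. This proves the last statement.
\end{proof}

The group $G$ acts on $G'$ and $\mathfrak{g}'$ by conjugation, and the projection $G'\to G'/B'=G/B$ is $B$-equivariant. In particular, $V=\mathfrak{g}'/\mathfrak{b}'$ is a quotient of the $G$-module $\mathfrak{g}'$.

All dg algebras below are augmented and live in cohomological degrees $\leq 0$. Let $\Lambda$ be the exterior algebra $\Lambda(V^*)^{[1]}$, with $V^*$ in degree $-1$ and with zero differential.

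\begin{pr}\label{koszul}
There is a commutative dg $Z$-algebra $P$ in $\cG$ with the following properties.
\begin{enumerate}
\item $P$ is a bounded complex whose terms are Frobenius twists and are flat over $Z$.
\item The augmentation $P\to k$ extends that of $Z$ and is a quasi-isomorphism.
\item There is a quasi-isomorphism $\Lambda\to P\otimes_Zk$ of dg algebras in $\cG$.
\end{enumerate}
\end{pr}
\begin{proof}
Let $\Omega\simeq N^-\times B'$ be the preimage of the open cell in $G'$. It is affine and $T$-stable. Since $\phi$ is \'etale at $1$, the scheme $\phi^{-1}(0)\cap\Omega$ is the disjoint union of the reduced point $1$ and a closed $T$-stable subscheme. Choose $f\in k[\Omega]$ that vanishes on this subscheme and satisfies $f(1)=1$. Replacing $f$ by its component of weight zero, we may assume that $f$ is $T$-invariant.

Then $O=k[\Omega][f^{-1}]$ is an $X$-graded $\Dist(N)$-module algebra, and it is flat over $k[N^-B/B]$. The equivariant map $\phi^* : (\mathfrak{g}')^*\to O$ takes a basis to a set of $\dim G'$ generators of the maximal ideal of the smooth point $1$. Hence its Koszul complex $O\otimes\Lambda((\mathfrak{g}')^*)$ is a resolution of $k$. Let $P$ be the Frobenius twist of this complex. It satisfies (1) and (2).

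The dg algebra $P\otimes_Zk$ is the twist of $k[B'][f^{-1}]\otimes\Lambda((\mathfrak{g}')^*)$. By Lemma \ref{logarithm}, its differential vanishes on the annihilator $V^*$ of $\mathfrak{b}'$ in $(\mathfrak{g}')^*$. So it contains $\Lambda$ as a dg subalgebra in $\cG$. To see that the inclusion is a quasi-isomorphism, forget the action and choose a linear complement to $V^*$. A basis of this complement gives $\dim B'$ generators of the maximal ideal of $1$ in $k[B'][f^{-1}]$. Thus $P\otimes_Zk$ is the tensor product of $\Lambda$ and a Koszul resolution of $k$.
\end{proof}

\section{Cohomology of $u^+$}

For $L\in\cG$ we let $U^+$ act on the graded dual of $L$ by $(xf)(l)=f(S^{-1}(x)l)$. If $D$ is a dg algebra in $\cG$, denote by $C(D)$ the graded dual of its reduced bar construction. The bar differential does not permute tensor factors, so $C(D)$ is a complex in $\cG$, concentrated in degrees $\geq 0$. Its cohomology is $\Ext^{\bullet}_D(k,k)$. In this section $\Ext$ and $\RHom$ are formed for $X$-graded modules and summed over all shifts of weights. The contravariant functor $C$ preserves quasi-isomorphisms.

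\begin{lm}\label{weights}
If $\ell>h$, then no nonempty sum of distinct positive roots lies in $\ell X$.
\end{lm}
\begin{proof}
Suppose that $\ell\nu$ is such a sum, with $\nu\in X$. Then $\nu\neq 0$, and $\rho-\ell\nu$ is a weight of the Weyl module of highest weight $\rho$. Thus $(\rho-\ell\nu,\rho-\ell\nu)\leq(\rho,\rho)$. Since each $2(\alpha,\nu)/(\alpha,\alpha)$ is an integer, we get
$$\ell(\nu,\nu)\leq 2(\rho,\nu)=\sum_{\alpha>0}(\alpha,\nu)\leq\sum_{\alpha>0}\frac{2(\alpha,\nu)^2}{(\alpha,\alpha)}=h(\nu,\nu).$$
The last equality holds because both sides are invariant quadratic forms in $\nu$ with trace $|\Phi|$. Hence $\ell\leq h$.
\end{proof}

\begin{pr}\label{operators}
There is an algebra homomorphism $\chi : S(V)^{[1]}\to H^{\bullet}(u^+,k)$, with components $\chi_d : S^d(V)^{[1]}\to H^{2d}(u^+,k)$, that has the following properties.
\begin{enumerate}
\item Each $\chi_d$ is induced by a morphism $S^d(V)^{[1]}[-2d]\to C(u^+)$ in the derived category $D^+(\cG)$.
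\item $H^{\bullet}(u^+,k)$ is a finitely generated right $S(V)$-module via $\chi$.
\item If $\ell>h$, then $\chi$ is an isomorphism onto $H^{\bullet}(\ub,k)=\bigoplus_{\lambda\in\ell X}H^{\bullet}(u^+,k)_{\lambda}$.
\end{enumerate}
\end{pr}
\begin{proof}
By Lemma \ref{flip}, the ordinary tensor product algebra $P\otimes Q$ is a dg algebra in $\cG$. Since $Z$ is central in both factors, so is its quotient $R=P\otimes_ZQ$. Put $\overline{P}=P\otimes_Zk$. We have morphisms of dg algebras in $\cG$
$$u^+\longleftarrow R\longrightarrow\overline{P}\longleftarrow\Lambda .$$
The first is a quasi-isomorphism because $Q$ is free over $Z$, and the last is one by Proposition \ref{koszul}. They define a morphism $C(\Lambda)\to C(u^+)$ in $D^+(\cG)$. Let $\chi$ be the induced homomorphism of $\Ext$-algebras. Its source is $\Ext^{\bullet}_{\Lambda}(k,k)=S(V)^{[1]}$, with $V$ in degree $2$.

The exterior degree gives an additional grading of $\Lambda$ in $\cG$, and hence a decomposition of $C(\Lambda)$ into a direct sum of subcomplexes. The $d$-th summand has cohomology $S^d(V)^{[1]}$, concentrated in degree $2d$. It is therefore isomorphic to $S^d(V)^{[1]}[-2d]$ in $D^+(\cG)$, which proves (1).

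Consider the dg $\overline{P}$-module $Y=\RHom_R(\overline{P},k)$. Adjunction gives an isomorphism
$$H^{\bullet}(u^+,k)\simeq\Ext^{\bullet}_R(k,k)\simeq\Ext^{\bullet}_{\overline{P}}(k,Y)$$
of right modules over $\Ext^{\bullet}_{\overline{P}}(k,k)=S(V)^{[1]}$. Under this isomorphism $\chi$ is induced by the natural map $k\to Y$. Now $R$ is a bounded complex of flat right $Q$-modules, and $\overline{P}=R\otimes_Qk$. Hence
$$H^{\bullet}(Y)\simeq\Ext^{\bullet}_Q(k,k),$$
and this space is finite-dimensional by Lemma \ref{resolution}. Since $\overline{P}$ lives in degrees $\leq 0$ and $H^0(\overline{P})=k$, truncation shows that $Y$ is a finite iterated extension of shifts of $k$. As $S(V)$ is noetherian, (2) follows.

All weights of $\overline{P}$ lie in $\ell X$, so $Y$ decomposes according to the cosets of $\ell X$. If $\ell>h$, then Lemmas \ref{resolution} and \ref{weights} show that $k\to Y$ is a quasi-isomorphism onto the summand corresponding to the zero coset. This proves (3).
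\end{proof}

\section{The Steinberg module}

An {\it equivariant $u^+$-module} is an object $L\in\cG$ together with a $u^+$-module structure $u^+\otimes L\to L$ that is a morphism in $\cG$. Here $u^+$ carries the adjoint action. Every $M\in\cG$ is equivariant for the $u^+$-action obtained by restriction. The terms of the bar resolution of $k$ over $u^+$ are also equivariant, with $u^+$ acting by left multiplication.

If $L$ and $M$ are equivariant and $L$ is finite-dimensional, then $\Hom_{u^+}(L,M)$ is an object of $\cG$ via $(xf)(l)=\sum x_2f(S^{-1}(x_1)l)$. Indeed, for $y\in u^+$ we have
$$(xf)(yl)=\sum\big(\ad(x_3S^{-1}(x_2))y\big)\,x_4f(S^{-1}(x_1)l)=y\,(xf)(l).$$
In particular, $M^{u^+}$ is a subobject of $M$ for every $M\in\cG$. Let $\cG_0$ be the full subcategory of $\cG$ whose objects are annihilated by all $E_i$. Then $M\mapsto M^{u^+}$ is right adjoint to the inclusion $\cG_0\to\cG$.

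Let $St$ be the Weyl module of highest weight $(\ell-1)\rho$. It has dimension $\ell^s$, which is also the dimension of $u^+$. The next lemma is standard (cf. \cite{aw}); we include the short proof.

\begin{lm}\label{steinberg}
$St$ is a free $u^+$-module of rank one, and $St^{u^+}$ is its highest weight line.
\end{lm}
\begin{proof}
Let $w$ be a lowest weight vector. The braid operators act bijectively on $St$, they satisfy $T_i(xm)=T_i(x)T_i(m)$, and $T_iw$ is a nonzero multiple of $E_i^{\ell-1}w$ (5.2.2, 37.1.2 and 41.2.4 of \cite{lus2}). By induction on $j$, the vector $T_{i_1}\cdots T_{i_j}w$ is a multiple of $E_{\beta_j}^{\ell-1}\cdots E_{\beta_1}^{\ell-1}w$. Therefore $ew\neq 0$ for $e=E_{\beta_s}^{\ell-1}\cdots E_{\beta_1}^{\ell-1}$.

The module $u^+$ is indecomposable projective over the self-injective algebra $\ub$, so its socle is one-dimensional. This socle is spanned by $e$, which has the largest weight in $u^+$. Hence the map $u^+\to St$, $x\mapsto xw$, is injective, and it is bijective for dimension reasons.
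\end{proof}

Put $\Sigma=St\otimes k_{-(\ell-1)\rho}$. This $\Bz$-module is injective over $\ub$, and $\Sigma^{u^+}$ is the trivial module $k$. Define a functor
$$\sigma : \cG\to\cG_0,\qquad \sigma(M)=(M\otimes\Sigma)^{u^+}.$$

\begin{pr}\label{retraction}
The functor $\sigma$ is exact, and its restriction to $\cG_0$ is isomorphic to the identity. Moreover, injective objects of $\cG$ and injective $\Bz$-modules are injective over $u^+$ and over $\ub$.
\end{pr}
\begin{proof}
Since $\ub$ is a Hopf algebra, $M\otimes\Sigma$ is injective over $\ub$ for every $M$. A short exact sequence tensored with $\Sigma$ therefore splits over $\ub$, and so $\sigma$ is exact. If $M\in\cG_0$, then $E_i$ acts on $M\otimes\Sigma$ as $K_i\otimes E_i$, whence $\sigma(M)=M\otimes\Sigma^{u^+}=M$. Finally, if $M$ is injective in either category, then the embedding $M\to M\otimes\Sigma$ splits.
\end{proof}

Let $k\to J^{\bullet}$ be the graded dual of the reduced bar resolution of the trivial right $U^+$-module. Its terms are graded duals of free right modules, so they are injective in $\cG$. Their weights are $\leq 0$ and their weight spaces are finite-dimensional, so they are locally finite. Thus $J^{\bullet}$ is also an injective resolution in the category of $\Bz$-modules. By Proposition \ref{retraction}, the complex $(J^{\bullet})^{u^+}$ computes $H^{\bullet}(u^+,k)$.

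\begin{tr}\label{universal}
For every $d\geq 0$ there is a morphism of complexes of $\Bz$-modules
$$c_d : S^d(V)^{[1]}[-2d]\to (J^{\bullet})^{\ub}$$
that induces $\chi_d$ in cohomology. In particular, $\chi_d$ is the restriction of a class in $\Ext^{2d}_{\Bz}(S^d(V)^{[1]},k)$.
\end{tr}
\begin{proof}
Let $L_{\bullet}\to k$ be the reduced bar resolution over $u^+$. We have quasi-isomorphisms of complexes in $\cG$
$$C(u^+)=\Hom_{u^+}(L_{\bullet},k)\longrightarrow\mathrm{Tot}\,\Hom_{u^+}(L_{\bullet},J^{\bullet})\longleftarrow (J^{\bullet})^{u^+}.$$
Hence Proposition \ref{operators}(1) provides a morphism
$$f : S^d(V)^{[1]}[-2d]\to (J^{\bullet})^{u^+}$$
in $D^+(\cG)$ with $H^{2d}(f)=\chi_d$. The source and the target of $f$ are complexes in $\cG_0$, although the intermediate complexes used to define $f$ need not be.

Being exact, $\sigma$ extends termwise to a functor $D^+(\cG)\to D^+(\cG_0)$ that commutes with cohomology. By Proposition \ref{retraction}, $\sigma(f)$ is a morphism between the same two complexes, now in $D^+(\cG_0)$, and
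$$H^{2d}(\sigma(f))=\sigma(\chi_d)=\chi_d .$$
The terms of $(J^{\bullet})^{u^+}$ are injective in $\cG_0$, because the functor of invariants is right adjoint to an exact functor. Therefore $\sigma(f)$ is represented by a morphism of complexes $c_d$. The weights of its image lie in $\ell X$, so the image is contained in $(J^{\bullet})^{\ub}$.
\end{proof}

\begin{rem}
Another exact functor $\cG\to\cG_0$ that is the identity on $\cG_0$ is given by restriction along Lusztig's section of $\Fr|_{U^+}$ (35.1.8 of \cite{lus2}). For algebraic groups the two constructions are compared in \cite{groskan}.
\end{rem}

\section{Finite generation}

We use Theorems 1.1 and 1.5 of \cite{tvdk}. They say that if $C$ is a finitely generated commutative $G$-algebra and $L$ is a finitely generated $C$-module with a compatible $G$-action, then $H^{\bullet}(G,C)$ is a finitely generated algebra and $H^{\bullet}(G,L)$ is a noetherian module over it.

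\begin{lm}\label{borel}
Let $C$ be a finitely generated commutative $G$-algebra, and let $L$ be a finitely generated $C$-module with a compatible rational action of $B$. Then $H^{\bullet}(B,L)$ is a noetherian $H^{\bullet}(G,C)$-module.
\end{lm}
\begin{proof}
The sheaf of algebras on $G/B$ associated with the $B$-algebra $C$ is $\mathcal{O}_{G/B}\otimes C$, since the action on $C$ extends to $G$. The sheaf associated with $L$ is locally finitely generated over it, and so defines a coherent sheaf on $G/B\times\mathrm{Spec}\,C$. As $G/B$ is projective, the $C$-modules $R^j\ind_B^GL$ are finitely generated, and they vanish for $j>\dim G/B$. It remains to apply the quoted theorems to the spectral sequence of $H^{\bullet}(G,C)$-modules
$$H^i(G,R^j\ind_B^GL)\Rightarrow H^{i+j}(B,L)$$
(see I.4.5 and I.5.12 of \cite{jan}).
\end{proof}

\begin{tr}\label{cfg}
Let $A$ be a finitely generated commutative $k$-algebra on which $G$ acts rationally by automorphisms. Let $M$ be a $\Gz$-module that is also a finitely generated $A$-module, in such a way that $A^{[1]}\otimes M\to M$ is a morphism of $\Gz$-modules. Then $H^{\bullet}(\Gz,A^{[1]})$ is a finitely generated $k$-algebra, and $H^{\bullet}(\Gz,M)$ is a noetherian module over it.
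\end{tr}
\begin{proof}
By (\ref{kempf}) we may replace $\Gz$ by $\Bz$. For a $\Bz$-module $L$, regard $L^{\ub}$ as a $B$-module by undoing the Frobenius twist. The resulting functor is right adjoint to the exact monoidal functor $(-)^{[1]}$. Let $\mathbf{R}$ be its right derived functor. By Proposition \ref{retraction}, the cohomology of $\mathbf{R}(L)\in D^+(B)$ is $H^{\bullet}(\ub,L)$. The hypercohomology spectral sequence of $\mathbf{R}(L)$ is the Lyndon--Hochschild--Serre spectral sequence
$$E_2^{i,j}(L)=H^i(B,H^j(\ub,L))\Rightarrow H^{i+j}(\Bz,L).$$
Adjunction gives pairings $\mathbf{R}(L)\otimes\mathbf{R}(L')\to\mathbf{R}(L\otimes L')$ that induce the cup products. So $E(A^{[1]})$ is a spectral sequence of algebras, and $E(M)$ is a spectral sequence of modules over it.

Put $C=A\otimes S(\mathfrak{g}')$. This is a finitely generated commutative $G$-algebra. The surjection $\mathfrak{g}'\to V$ and the map $\chi$ define a homomorphism of $B$-algebras
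$$C\to A\otimes H^{\bullet}(\ub,k)=H^{\bullet}(\ub,A^{[1]}).$$
It induces an algebra homomorphism $\psi : H^{\bullet}(G,C)\to E_2(A^{[1]})$.

We first show that the image of $\psi$ consists of permanent cycles. By Theorem \ref{universal}, for every $d$ the map $A\otimes S^d(\mathfrak{g}')\to H^{2d}(\ub,A^{[1]})$ is induced by a morphism
$$A\otimes S^d(\mathfrak{g}')[-2d]\to A\otimes\mathbf{R}(k)\to\mathbf{R}(A^{[1]})$$
in $D^+(B)$. This morphism gives a map of hypercohomology spectral sequences. The source spectral sequence has a single row, so all its differentials vanish. Hence the image of $H^{i}(B,A\otimes S^d(\mathfrak{g}'))$ in $E_2^{i,2d}(A^{[1]})$ consists of permanent cycles.

Next we show that $E_2(M)$ is noetherian over $H^{\bullet}(G,C)$. The actions of $A$ and $\ub$ on $M$ commute, because $\ub$ acts trivially on $A^{[1]}$. The powers of the augmentation ideal of $u^+$ define a finite filtration of $M$ by $A$-submodules. Each of its factors $M'$ is finitely generated over $A$ and trivial over $u^+$. By Proposition \ref{operators}(2),
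$$H^{\bullet}(u^+,M')=M'\otimes H^{\bullet}(u^+,k)$$
is finitely generated over $C$, where $S(\mathfrak{g}')$ acts by Yoneda products. By the long exact sequences, $H^{\bullet}(u^+,M)$ is finitely generated over $C$, and so is its direct summand $H^{\bullet}(\ub,M)$. On this summand the Yoneda product with an even class of $H^{\bullet}(\ub,k)$ agrees with the cup product. Now Lemma \ref{borel} applies.

By the first step, the cycles and boundaries of all orders in $E_2(M)$ are $H^{\bullet}(G,C)$-submodules. By the second step, the subquotient $E_{\infty}(M)$ is then a noetherian module over the finitely generated algebra $H^{\bullet}(G,C)$. This applies to $M=A^{[1]}$ as well. Thus $E_{\infty}(A^{[1]})$ is a finitely generated algebra, and $E_{\infty}(M)$ is noetherian over it. Both properties pass to the abutments, since the filtrations are finite in each degree.
\end{proof}

Let $\cN$ be the nilpotent cone of $G$, and let $k[\cN]_d$ be the component of degree $d$ of its coordinate ring. In good characteristic
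\begin{equation}\label{cone}
\ind_B^GS^d(V)\simeq k[\cN]_d,\qquad R^j\ind_B^GS^d(V)=0 \mbox{ for } j>0
\end{equation}
(see \cite{klt}, or Theorems 5.2.1 and 5.3.2 of \cite{bk}).

\begin{tr}\label{degeneration}
If $\ell>h$, then for every rational $G$-module $L$ and every $n\geq 0$ there is an isomorphism, natural in $L$,
$$H^n(\Gz,L^{[1]})\simeq\bigoplus_{d\geq 0}H^{n-2d}(G,L\otimes k[\cN]_d).$$
\end{tr}
\begin{proof}
By Theorem \ref{universal} and Proposition \ref{operators}(3), the sum of the morphisms $c_d$ is an isomorphism $\bigoplus_dS^d(V)[-2d]\to\mathbf{R}(k)$ in $D^+(B)$. The natural morphism $L\otimes\mathbf{R}(k)\to\mathbf{R}(L^{[1]})$ is also an isomorphism, because $\ub$ acts trivially on $L^{[1]}$. Hence
$$H^n(\Bz,L^{[1]})\simeq\bigoplus_{d\geq 0}H^{n-2d}(B,L\otimes S^d(V)).$$
Now use (\ref{kempf}), (\ref{cone}) and the generalized tensor identity.
\end{proof}

\section{Frobenius--Lusztig kernels}

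Let $k[\Gz]\subset U^*$ be the Hopf algebra spanned by the matrix coefficients of the finite-dimensional $\Gz$-modules. Its right comodules are the $\Gz$-modules. By Lemma \ref{flip}, the map dual to $\Fr$ embeds $k[G]$ into $k[\Gz]$ as a central Hopf subalgebra.

The algebra $U$ acts faithfully on the direct sum of all finite-dimensional $\Gz$-modules. This follows from the corresponding fact for the modified algebra (25.2.1 of \cite{lus2}), since the weights separate the elements of $U^0$. Therefore the dual of every finite-dimensional Hopf subalgebra of $U$ is a quotient Hopf algebra of $k[\Gz]$. The finite-dimensional quotient Hopf algebras of $k[\Gz]$ are, by definition, the coordinate algebras of the {\it finite quantum subgroups} of $\Gz$.

\begin{lm}\label{projective}
$k[\Gz]$ is a finitely generated projective $k[G]$-module of rank $\dim u=\ell^{\dim G}$.
\end{lm}
\begin{proof}
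Since $u$ is normal, the $u$-invariants of the right regular comodule $k[\Gz]$ form a subcomodule on which $U$ acts through $\Fr$. Each element of $k[\Gz]$ is a matrix coefficient of the subcomodule that it generates. Thus $k[\Gz]^u=k[G]$. The canonical map
$$k[\Gz]\otimes_{k[G]}k[\Gz]\to k[\Gz]\otimes u^*,\qquad f\otimes f'\mapsto\sum ff'_1\otimes f'_2|_u,$$
is surjective, because $u^*$ is a quotient Hopf algebra of $k[\Gz]$. By Theorem 1.7 of \cite{kt}, surjectivity of the canonical map for a finite-dimensional Hopf algebra implies that the map is bijective and that the comodule algebra is finitely generated and projective over its invariants. Bijectivity gives the rank.
\end{proof}

For a closed subgroup scheme $\Gamma\subseteq G$ with defining ideal $I_{\Gamma}$, put
$$k[\Gamma_{\zeta}]=k[\Gz]/I_{\Gamma}k[\Gz].$$
This is a Hopf algebra, and its comodules are called {\it $\Gamma_{\zeta}$-modules}. The Frobenius--Lusztig kernel $U_{\zeta}(G_r)$ is a Hopf subalgebra of $U$ of dimension $(\ell p^r)^{\dim G}$ that contains $u$ and is mapped by $\Fr$ onto $\Dist(G_r)$ (cf. \cite{drup1}). Comparing dimensions by means of Lemma \ref{projective}, we see that it is dual to $k[\Gamma_{\zeta}]$ for $\Gamma=G_r$.

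\begin{pr}\label{subgroups}
Suppose that $\Gamma\backslash G$ is affine, as it is when $\Gamma$ is finite, and put $A=k[\Gamma\backslash G]$. Then $H^{\bullet}(\Gamma_{\zeta},k)\simeq H^{\bullet}(\Gz,A^{[1]})$. This algebra is finitely generated, and $H^{\bullet}(\Gamma_{\zeta},L)$ is a noetherian module over it for every finite-dimensional $\Gamma_{\zeta}$-module $L$.
\end{pr}
\begin{proof}
The algebra $A$ is a finitely generated right coideal subalgebra of $k[G]$. Its augmentation ideal generates $I_{\Gamma}$, and $k[G]$ is faithfully flat over it. By Lemma \ref{projective}, $k[\Gz]$ is faithfully flat over $A$ as well. In this situation Theorem 1 of \cite{tak} states that the induction functor
$$L\mapsto\ind L=L\,\square_{k[\Gamma_{\zeta}]}\,k[\Gz]$$
is an equivalence from the category of $\Gamma_{\zeta}$-modules to the category of right $A^{[1]}$-modules in $\Gz$-modules, and that $\ind k=A^{[1]}$. By Lemma \ref{flip}, there is no difference between right and left $A^{[1]}$-modules.

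In particular, $\ind$ is exact. Hence restriction followed by the evaluation map $\ind L\to L$ is an isomorphism $H^{\bullet}(\Gz,\ind L)\simeq H^{\bullet}(\Gamma_{\zeta},L)$, and it is compatible with cup products. If $L$ is finite-dimensional, then $\ind L$ has finite length as an equivariant $A^{[1]}$-module. So it is generated over $A$ by a finite-dimensional $\Gz$-submodule, and Theorem \ref{cfg} applies.
\end{proof}

\begin{tr}\label{finite}
Let $H$ be a finite-dimensional Hopf algebra whose dual is a quotient Hopf algebra of $k[\Gz]$. Then $H$ has finitely generated cohomology. In particular, this holds for every finite-dimensional Hopf subalgebra of $U$, and so for all Frobenius--Lusztig kernels $U_{\zeta}(G_r)$.
\end{tr}
\begin{proof}
The image of $k[G]$ in $H^*$ is the coordinate algebra of a finite subgroup scheme $\Gamma\subset G$. Thus $H$ is a Hopf subalgebra of $H'=k[\Gamma_{\zeta}]^*$, which is finite-dimensional by Lemma \ref{projective}. By \cite{nz}, $H'$ is free over $H$. For a finite-dimensional $H$-module $L$ we get an isomorphism of $H^{\bullet}(H',k)$-modules
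$$H^{\bullet}(H,L)\simeq H^{\bullet}(H',\Hom_H(H',L)).$$
On the left the action is given by the restriction map $H^{\bullet}(H',k)\to H^{\bullet}(H,k)$. By Proposition \ref{subgroups}, both $H^{\bullet}(H,k)$ and $H^{\bullet}(H,L)$ are finitely generated modules over the finitely generated algebra $H^{\bullet}(H',k)$. The theorem follows.
\end{proof}

\begin{cor}\label{formula}
If $\ell>h$ and $\Gamma\backslash G$ is affine, then there are isomorphisms of vector spaces
$$H^n(\Gamma_{\zeta},k)\simeq\bigoplus_{d\geq 0}H^{n-2d}(\Gamma,k[\cN]_d).$$
In particular, the dimensions of the spaces $H^n(U_{\zeta}(G_r),k)$ are the same for all $\ell>h$.
\end{cor}
\begin{proof}
Combine Proposition \ref{subgroups} with Theorem \ref{degeneration} for $L=k[\Gamma\backslash G]$. The tensor identity and the exactness of $\ind_{\Gamma}^G$ give $H^{\bullet}(G,L\otimes k[\cN]_d)\simeq H^{\bullet}(\Gamma,k[\cN]_d)$.
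\end{proof}

The proofs of Theorems \ref{cfg} and \ref{finite} use the assumption that $p$ is good only through Lemma \ref{logarithm}.

\begin{question}
Do Theorems \ref{cfg} and \ref{finite} remain true in bad characteristic, and for roots of unity of arbitrary order?
\end{question}

\section{Examples}

Assume that $\ell>h$. If $\Gamma$ is linearly reductive, then Corollary \ref{formula} says that $\Gamma_{\zeta}$ has no odd cohomology and that $H^{2d}(\Gamma_{\zeta},k)\simeq k[\cN]_d^{\Gamma}$. For the trivial group this is the known description of $H^{\bullet}(u,k)$ from \cite{gk, drup1}. For $\Gamma=G(\mathbb{F}_{p^r})$, the corollary computes the cohomology of a Hopf algebra of dimension $\ell^{\dim G}|G(\mathbb{F}_{p^r})|$ as the cohomology of this finite group with coefficients in $k[\cN]$.

Now let $G=SL_2$ and $p>2$. The condition $\ell>h=2$ holds automatically, and $k[\cN]_d$ is the induced module $H^0(2d)$ of dimension $2d+1$. By \cite{aj}, the nonzero groups $H^j(G_1,H^0(2d))$ are those with
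$$(d,j)=(pb,2i),\ b\geq 0, \qquad\mbox{or}\qquad (d,j)=(pb-1,2i+1),\ b\geq 1,$$
where $i\geq 0$. In both cases the dimension is $2b+2i+1$. Thus the Poincar\'e series of $H^{\bullet}(U_{\zeta}(G_1),k)$ equals
$$\sum_{b\geq 0,\ i\geq 0}(2b+2i+1)\,t^{2pb+2i}+\sum_{b\geq 1,\ i\geq 0}(2b+2i+1)\,t^{2pb+2i-1}.$$
The first class of odd degree occurs in degree $2p-1$. The series has a pole of order three at $t=1$, so the cohomology ring has Krull dimension three.

\end{document}
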